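\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\chz}{c_{\mathrm{HZ}}}
\newcommand{\fs}{\omega_{\mathrm{FS}}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\QBG}{\mathrm{QBG}}

\begin{document}
\title{On the Hofer--Zehnder Capacity of Coadjoint Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Hofer--Zehnder capacity of every coadjoint orbit of a compact connected Lie group. It is the weight of a greedy path in the quantum Bruhat graph from the longest element to the identity. This extends the known formulas in types $A$ and $C$ to the orthogonal and exceptional groups.
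\end{abstract}

\section{Introduction}
The \emph{Hofer--Zehnder capacity} of a symplectic manifold measures how much a Hamiltonian can oscillate before its flow must have a nonconstant periodic orbit of period at most $1$ \cite{HZ}. Hofer and Viterbo computed it for projective space using holomorphic spheres \cite{HV}. Their method led to a general upper bound in terms of Gromov--Witten invariants \cite{Lu,Us}. Matching lower bounds were obtained from circle actions, for instance on Grassmannians and the other compact Hermitian symmetric spaces \cite{HS,Bi}.

These spaces are coadjoint orbits of compact groups. The Gromov width of coadjoint orbits was treated in all types in \cite{CC1,FLP}. For the Hofer--Zehnder capacity, Caviedes Castro gave an upper bound in terms of paths in the Bruhat graph, and a lower bound coming from linear Hamiltonians \cite{CC2}. The two bounds agree in types $A$ and $C$. In the other types they generally differ, and to our knowledge the exact value has remained open. For example, on the variety of isotropic $3$-planes in $\C^{2n}$, $n\ge4$, linear Hamiltonians give $3$, while the upper bound is $4$.

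In this paper we show that the upper bound is the exact value in all types. For the orbit $\cO_\lambda$ through any real dominant weight $\lambda$, we prove that
\[\chz(\cO_\lambda,\omega_\lambda)=\langle\lambda,\beta_1^\vee+\ldots+\beta_r^\vee\rangle,\]
where $\beta_1,\ldots,\beta_r$ label a greedy path in the quantum Bruhat graph (Theorem~\ref{main}). The new part is the lower bound. It follows from a criterion that applies to any smooth projective variety (Theorem~\ref{criterion}).

One step of our argument resembles the idea used by Lenart and Schultze to compare two models of affine crystals \cite{LS}. They forget a path in the quantum Bruhat graph, keep only its columns, and recover the path greedily; in types $B$ and $D$ this requires a parity correction. We do not need their bijection itself, but we likewise read the weight of the greedy path off a single column, which we view as a Pl\"ucker coordinate. This produces a grading of the Pl\"ucker space in which their parity condition reappears (Example~\ref{parity}). The circle action defined by the grading does not preserve $\cO_\lambda$ in general. We address this by degenerating $\cO_\lambda$, and by showing that fast periodic orbits would give rise to a holomorphic arc that cannot exist.

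\section{Background}
\subsection{Root systems}
Let $G$ be a simply connected complex semisimple group, with maximal torus and Borel subgroup $T\subset B$, and Lie algebras $\mathfrak h\subset\mathfrak b\subset\mathfrak g$. We write $\Phi\supset\Phi^+$ for the roots and the positive roots, $e_\alpha$ for the root vectors, and $\rho$ for half the sum of the positive roots. The simple roots and the fundamental weights are $\alpha_i$ and $\varpi_i$, for $i\in I$. A subset $J\subset I$ determines a root subsystem $\Phi_J$. The Weyl group $W$ has length function $\ell$ and longest element $w_0$.

The \emph{quantum Bruhat graph} $\QBG(W)$ of \cite{BFP} has vertex set $W$. For $\beta\in\Phi^+$, it has an \emph{up edge} $w\to ws_\beta$ if $\ell(ws_\beta)=\ell(w)+1$, and a \emph{down edge} $w\to ws_\beta$ if $\ell(ws_\beta)=\ell(w)-2\langle\rho,\beta^\vee\rangle+1$. The \emph{$\lambda$-weight} of a path is the sum of $\langle\lambda,\beta^\vee\rangle$ over its down edges.

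\subsection{Coadjoint orbits}\label{orbits}
Let $\lambda\ne0$ be a nonnegative real combination of the $\varpi_i$, and let $\cO_\lambda$ be the corresponding coadjoint orbit of the compact form of $G$. Every coadjoint orbit of a compact connected group, other than a point, arises in this way. We identify $\cO_\lambda$ with $G/P$, where $P\supset B$ is the parabolic subgroup determined by the simple roots orthogonal to $\lambda$.

The Kirillov--Kostant--Souriau form $\omega_\lambda$ is K\"ahler. We normalize it so that the $T$-stable sphere joining two distinct points $wP$ and $ws_\beta P$, for $\beta\in\Phi^+$, has area $\langle\lambda,\beta^\vee\rangle$. Its class depends linearly on $\lambda$, and the K\"ahler classes on $G/P$ correspond to the weights in the same open face of the dominant chamber as $\lambda$.

The Fubini--Study form $\fs$ on a projective space is normalized so that lines have area $1$. If $\lambda$ is integral, let $V(\lambda)$ be the irreducible representation with highest weight vector $v_\lambda$. Then $G/P$ is the orbit of $[v_\lambda]$ in $\PP(V(\lambda))$, and $\fs$ restricts to the class of $\omega_\lambda$.

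\subsection{The Hofer--Zehnder capacity}
Let $(M,\omega)$ be a closed connected symplectic manifold. A function $H$ \emph{generates} the vector field $\xi$ if $\omega(\xi,\cdot)=dH$.

\begin{definition}\cite{HZ}
A smooth function $H:M\to\R$ is \emph{admissible} if it attains both its minimum and its maximum on nonempty open sets, and its flow has no nonconstant periodic orbit of period at most $1$. The capacity $\chz(M,\omega)$ is the supremum of the \emph{oscillation} $\max H-\min H$ over all admissible $H$.
\end{definition}

We have $\chz(M,a\omega)=a\,\chz(M,\omega)$ for $a>0$. By Moser's theorem, cohomologous K\"ahler forms on a compact complex manifold have the same capacity. The upper bound rests on the following two results.

\begin{theorem}{\rm \cite{Lu}, \cite[Theorem~1.1]{Us}}\label{gw}
Suppose that a genus zero Gromov--Witten invariant $\langle[\mathrm{pt}],\sigma,[\mathrm{pt}]\rangle_{A}$ of $M$ is nonzero, where $A\in H_2(M)$ and $\sigma$ is a homology class of even degree. Then $\chz(M,\omega)\le\omega(A)$.
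\end{theorem}

\begin{theorem}{\rm \cite[Theorem~9.1]{FW}}\label{fw}
Suppose that the points $w_0P$ and $P$ of $G/P$ are joined by a chain of $T$-stable spheres of total class $A'$. Then $\langle[\mathrm{pt}],\sigma,[\mathrm{pt}]\rangle_{A}\ne0$ for some Schubert class $\sigma$ and some $A$ such that $A'-A$ is effective or zero.
\end{theorem}

\section{The greedy path and the capacity in types $A_{n-1}$ and $C_n$}
The results of this section are known \cite{Jo,Ko,CC2}. We include their short proofs, as the general case builds on them.

\subsection{The greedy path and the upper bound}
The following algorithm, valid in all types, always takes a highest available root. Its output is Kostant's cascade.

\begin{algorithm}\label{greedy} (``greedy'')

let $J_1:=I$, $i:=1$;

while $J_i\ne\emptyset$ do

\hspace{12pt} let $\beta_i$ be the highest root of an irreducible component of $\Phi_{J_i}$;

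\hspace{12pt} let $J_{i+1}:=\{j\in J_i:\langle\alpha_j,\beta_i^\vee\rangle=0\}$, $i:=i+1$;

end do;

return the sequence $\beta_1,\ldots,\beta_r$ of chosen roots.
\end{algorithm}

The sets $\Psi_i:=\Phi^+_{J_i}\setminus\Phi^+_{J_{i+1}}$ partition $\Phi^+$. We define
\[d(\lambda):=\langle\lambda,\beta_1^\vee+\ldots+\beta_r^\vee\rangle.\]

\begin{lemma}\label{cascade}
\begin{enumerate}
\item We have $\Psi_i=\{\alpha\in\Phi_{J_i}:\langle\alpha,\beta_i^\vee\rangle>0\}$. If $\alpha\in\Psi_i\setminus\{\beta_i\}$, then $\langle\alpha,\beta_i^\vee\rangle=1$ and $\beta_i-\alpha\in\Psi_i$.
\item Every $\gamma\in\Phi^+_{J_{i+1}}$ is orthogonal to $\beta_i$, and $\gamma\pm\beta_i\notin\Phi$. In particular, the $\beta_i$ are pairwise orthogonal.
\item The roots $\beta_1,\ldots,\beta_r$ label a path of down edges from $w_0$ to $1$ in $\QBG(W)$. Its $\lambda$-weight is $d(\lambda)$.
\end{enumerate}
\end{lemma}

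\begin{proof}
The root $\beta_i$ is dominant for $\Phi_{J_i}$, which gives the description of $\Psi_i$. It is long in its component, so $\langle\alpha,\beta_i^\vee\rangle=1$ for $\alpha\in\Psi_i\setminus\{\beta_i\}$. Then $\beta_i-\alpha=-s_{\beta_i}\alpha$ is a root whose pairing with $\beta_i^\vee$ is $1$. This proves (1). In (2), the sum $\gamma+\beta_i$ is not a root by the maximality of $\beta_i$, and $\gamma-\beta_i$ is its image under $s_{\beta_i}$.

Let $w_i$ be the longest element of the Weyl group of $\Phi_{J_i}$. The reflection $s_{\beta_i}$ sends $\Psi_i$ to $-\Psi_i$ and fixes $\Phi_{J_{i+1}}$. The element $w_{i+1}$ permutes $\Psi_i$ and sends $\Phi^+_{J_{i+1}}$ to its negative. Hence $w_i=w_{i+1}s_{\beta_i}$. Summing $\langle\alpha,\beta_i^\vee\rangle$ over $\Phi^+_{J_i}$ gives
\[2\langle\rho,\beta_i^\vee\rangle=|\Psi_i|+1=\ell(w_i)-\ell(w_{i+1})+1,\]
which proves (3).
\end{proof}

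\begin{proposition}{\rm (cf.\ \cite{CC2})}\label{upper}
We have $\chz(\cO_\lambda,\omega_\lambda)\le d(\lambda)$.
\end{proposition}

\begin{proof}
Project the greedy path to $G/P$, and omit the steps that do not change the coset. We get a chain of $T$-stable spheres from $w_0P$ to $P$ of total area $d(\lambda)$. Now apply Theorems~\ref{fw} and~\ref{gw}.
\end{proof}

\subsection{The lower bound in types $A_{n-1}$ and $C_n$}
A real dominant coweight $\eta$ defines a linear function on $\cO_\lambda$, with oscillation $\langle\lambda-w_0\lambda,\eta\rangle$. Its flow rotates the root plane of $\alpha$ with frequency $\langle\alpha,\eta\rangle$. If these frequencies are at most $1$, then no nonconstant orbit has period less than $1$. We can then make the function admissible, with an arbitrarily small loss, by scaling it down and flattening it near its extreme values.

In the usual coordinates $\lambda=\sum_i\lambda_i\varepsilon_i$, take $\eta=\varepsilon_1+\ldots+\varepsilon_{\lfloor n/2\rfloor}$ in type $A_{n-1}$, and $\eta=\frac12(\varepsilon_1+\ldots+\varepsilon_n)$ in type $C_n$. The oscillations are $\sum_{i\le n/2}(\lambda_i-\lambda_{n+1-i})$ and $\sum_i\lambda_i$, respectively. Both equal $d(\lambda)$, since the greedy roots are $\varepsilon_i-\varepsilon_{n+1-i}$ and $2\varepsilon_i$. So Proposition~\ref{upper} is sharp in these types.

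\begin{example}\label{gap}
Consider $\lambda=\varepsilon_1+\varepsilon_2+\varepsilon_3$ in type $D_n$, with $n\ge4$. The greedy roots are $\varepsilon_1\pm\varepsilon_2,\ \varepsilon_3\pm\varepsilon_4,\ldots$, so $d(\lambda)=4$. A nonzero linear function has an orbit of period $1/(\eta_1+\eta_2)$, and its oscillation is $2(\eta_1+\eta_2+\eta_3)\le3(\eta_1+\eta_2)$. Thus the above construction only reaches $3$.
\end{example}

\section{The capacity in arbitrary type}
We first obtain the number $d(\lambda)$ from a grading of $V(\lambda)$. We then convert gradings into admissible Hamiltonians.

\subsection{The level of a column}
In this subsection $\lambda$ is integral. By the \emph{column} of $w\in W$ we mean the extremal weight vector $v_{w\lambda}\in V(\lambda)$. When $V(\lambda)$ is the $k$th exterior power of the vector representation of a classical group, this is the wedge of the basis vectors indexed by $w(1),\ldots,w(k)$. Let $\Delta_w$ be the linear form on $V(\lambda)$ that takes the value $1$ on $v_{w\lambda}$ and vanishes on the other weight spaces.

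Let $F_k\subset V(\lambda)$ be the span of the vectors $x_1\cdots x_jv_\lambda$, where $j\le k$ and $x_1,\ldots,x_j\in\mathfrak g$. This is the PBW filtration, see \cite{Fe}. Each $F_k$ is $B$-stable, and $\mathfrak gF_k\subset F_{k+1}$.

\begin{definition}
The \emph{level} $\lev(w)$ of the column of $w$ is the least $k$ such that $v_{w\lambda}\in F_k$.
\end{definition}

Since $F_k$ is $T$-stable, it contains $v_{w\lambda}$ if and only if $\Delta_w(F_k)\neq0$. So $\lev(w)$ is the order of vanishing of the function $g\mapsto\Delta_w(gv_\lambda)$ at $g=1$. The second statement below goes back to Joseph and Kostant, cf.\ \cite{Jo,Ko}.

\begin{proposition}\label{level}
Every path from $w$ to $1$ in $\QBG(W)$ has $\lambda$-weight at least $\lev(w)$. Moreover, $\lev(w_0)=d(\lambda)$.
\end{proposition}

\begin{proof}
For an edge $w\to ws_\beta$, the vector $v_{w\lambda}$ is a multiple of $e_{w\beta}^{\,m}v_{ws_\beta\lambda}$, where $m=\langle\lambda,\beta^\vee\rangle$. Hence $\lev(w)\le\lev(ws_\beta)+m$. For an up edge the root $w\beta$ is positive, so $\lev(w)\le\lev(ws_\beta)$. This proves the first statement.

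Let $e:=\sum_ie_{-\beta_i}$. We claim that $[\mathfrak b,e]+\mathfrak b=\mathfrak g$. As the $\beta_i$ are linearly independent, $[\mathfrak h,e]$ contains every $e_{-\beta_i}$. Now let $\alpha\in\Psi_i\setminus\{\beta_i\}$ and $\gamma:=\beta_i-\alpha$. For $j<i$, we have $[e_\gamma,e_{-\beta_j}]=0$ by Lemma~\ref{cascade}(2). For $j>i$, we have $\langle\gamma-\beta_j,\beta_i^\vee\rangle=1$, so $[e_\gamma,e_{-\beta_j}]\in\mathfrak b$ by Lemma~\ref{cascade}(1). Thus $[e_\gamma,e]$ is a nonzero multiple of $e_{-\alpha}$ modulo $\mathfrak b$, and the claim follows. Consequently, the $B$-orbit of $e$ is dense in $\mathfrak g/\mathfrak b$.

The function $f(g):=\Delta_{w_0}(gv_\lambda)$ is $B$-semi-invariant on both sides. Its leading form at $1$ is therefore a nonzero $B$-semi-invariant polynomial on $\mathfrak g/\mathfrak b$, of degree $\lev(w_0)$. By density, it does not vanish at $e$. So $\lev(w_0)$ is the order of $f(\exp(se))$ at $s=0$. By Lemma~\ref{cascade}, $w_0$ is the product of the commuting reflections $s_{\beta_i}$, whence
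\[\lambda-w_0\lambda=\sum_i\langle\lambda,\beta_i^\vee\rangle\beta_i.\]
Comparing weights, and using linear independence again, we see that $f(\exp(se))$ is a constant multiple of $s^{d(\lambda)}$.
\end{proof}

\begin{example}\label{parity}
Let $\mathfrak g=\mathfrak{so}_N$ and $\lambda=\varepsilon_1+\ldots+\varepsilon_k$, with $2k<N$; compare \cite{CF}. A column is a set $C$ of $k$ letters from $\{1,\ldots,n,\overline n,\ldots,\overline1\}$ with distinct absolute values. The isotropic $k$-planes near the base point are the row spaces of the matrices
\[\left(\,I_k\ \middle|\ Y\ \middle|\ Z-\tfrac12S\,\right),\]
where $Z$ is skew-symmetric and $S$ is the Gram matrix of the rows of $Y$. The level of $C$ is the order of the corresponding minor at $Y=Z=0$.

Let $m$ be the number of entries of $C$ outside $\{1,\ldots,k\}$. The minor has no terms of degree less than $m$, and its part of degree $m$ is obtained by omitting $S$. This part vanishes exactly when it is a skew-symmetric determinant of odd size. In that case the part of degree $m+1$ is $\pm\frac12z^{t}Sz\neq0$, where $z$ is the vector of signed sub-Pfaffians. So the level is $m+1$ if
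\begin{enumerate}
\item the absolute values of the entries of $C$ are $1,\ldots,k$, and
\item an odd number of these entries are barred,
\end{enumerate}
and it is $m$ otherwise. These are the support and parity conditions in the definition of ``blocked off'' in \cite{LS}, for the columns $C$ and $(1,\ldots,k)$. For $C=\{\overline3,\overline2,\overline1\}$, the correction supplies the unit missing in Example~\ref{gap}.
\end{example}

We now isolate the property of the level that we need. Let $X\subset\PP(V)$ be a smooth connected projective variety, and $\widehat X\subset V\setminus\{0\}$ the cone over it. Given a grading $V=V_0\oplus\ldots\oplus V_d$ with $d\ge1$, we write $a=\sum_ka_k$ for $a\in V$. The \emph{level} of $a\ne0$ is the largest $k$ with $a_k\ne0$.

\begin{definition}\label{transversal}
The grading is \emph{transversal} for $X$ if the following hold:
\begin{enumerate}
\item $\widehat X$ contains a vector of level $0$ and a vector of level $d$;
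\item if $a(s)$ is a germ of a holomorphic arc in $\widehat X$ and $a(0)$ has level $c$, then $a_k(s)$ vanishes to order at least $k-c$ at $s=0$, for all $k>c$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pbw}
There is a grading of $V(\lambda)$ with $d\ge d(\lambda)$ that is transversal for $G/P$.
\end{proposition}

\begin{proof}
Let $d$ be minimal with $F_d=V(\lambda)$, and choose complements so that $F_k=V_0\oplus\ldots\oplus V_k$. We have $d\ge d(\lambda)$ by Proposition~\ref{level}. Condition (1) holds because $\widehat X$ contains $v_\lambda$ and spans $V(\lambda)$. Since $\widehat X$ is a single $G$-orbit, an arc in it has the form $a(s)=\exp(x(s))\,a(0)$, where $x(s)\in\mathfrak g$ and $x(0)=0$. If $a(0)\in F_c$, then the coefficient of $s^j$ in $a(s)$ lies in $F_{c+j}$. This is condition (2).
\end{proof}

\subsection{The degeneration}\label{degeneration}
In this subsection and the next, we fix a smooth connected projective variety $X\subset\PP(V)$ with a transversal grading. We also fix a number $0<\delta<1/8$, and a K\"ahler form $\omega$ on $X$ such that $[\omega]-[\fs]$ is a K\"ahler class.

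The use of degenerations to obtain symplectic lower bounds follows \cite{HK,FLP}. The logarithmic term that we add to the K\"ahler form is modeled on the symplectic version of A'Campo's monodromy \cite{AC} constructed by Fern\'andez de Bobadilla and Pe\l ka \cite{FP}; see also \cite{Mc}.

Let $\C^*$ act on $\PP(V)$ by $u\cdot[a]:=[\sum_ku^{-k}a_k]$. Define $\fs$ by a Hermitian metric in which the $V_k$ are orthogonal. The flow given by the action of $e^{2\pi\ii\theta}$, for $\theta\in\R$, is generated by
\[h([a]):=\frac{\sum_kk\,|a_k|^2}{\sum_k|a_k|^2}.\]
The fixed points form the subspaces $\PP(V_k)$, so $h$ takes integer values at them.

The group $\C^*$ acts on $X\times\PP^1\times\PP(V)$ by $u\cdot(x,t,x')=(x,ut,u\cdot x')$. It preserves the closure of the set $\{(x,t,t\cdot x):x\in X,\ t\in\C^*\}$. We apply equivariant resolution of singularities \cite[Chapter~3]{Kol} to this closure. The result is a smooth projective $\C^*$-variety $\cX$ with morphisms
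\[\pi:\cX\to X,\qquad t:\cX\to\PP^1,\qquad\varphi:\cX\to\PP(V),\]
having the following properties:
\begin{enumerate}
\item $\pi$ is invariant, while $t$ and $\varphi$ are equivariant;
\item $(\pi,t)$ identifies $t^{-1}(\C^*)$ with $X\times\C^*$, and $\varphi(y)=t(y)\cdot\pi(y)$ on this set;
\item the divisor of zeros of $t$ is $\sum_jm_jD_j$, where $m_j\geq1$ and the $D_j$ are smooth invariant divisors with normal crossings.
\end{enumerate}
Let $\xi$ be the vector field of the action of $e^{2\pi\ii\theta}$ on $\cX$. We regard tangent spaces as complex vector spaces, so that $(dt/t)(\xi)=2\pi\ii$.

An equivariant projective embedding gives an $S^1$-invariant K\"ahler form $\Omega_0$ on $\cX$, together with a function $h_0$ generating $\xi$. By property (2), $\Omega_0$ restricts to the same class $c_0\in H^2(X,\R)$ on all fibers over $\C^*$. Choose $\kappa>0$ so small that $\kappa|h_0|\le\delta/2$ and that $[\omega]-[\fs]-\kappa c_0$ is the class of a K\"ahler form $\omega_1$ on $X$. Set
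\[\Omega:=\varphi^*\fs+\kappa\Omega_0+\pi^*\omega_1.\]
This is an invariant K\"ahler form on $\cX$, with class $[\omega]$ on those fibers. With respect to $\Omega$, the field $\xi$ is generated by $h\circ\varphi+\kappa h_0$. For a positive $(1,1)$-form $\Theta$, we write $|v|^2_\Theta:=\frac12\Theta(v,\ii v)$, and we abbreviate $|v|_\Omega$ to $|v|$.

Let $r_j:=-\log\|\sigma_j\|^2$, where $\sigma_j$ is the canonical section of $\cO(D_j)$. By averaging and scaling the Hermitian metric, we may assume that $r_j$ is $S^1$-invariant and $r_j\ge1$. If $z_j$ is a local equation of $D_j$, then $r_j+\log|z_j|^2$ is smooth. It follows that $\ii\partial\bar\partial r_j$ extends smoothly to $\cX$. It also follows that $\partial r_j(\xi)$ is bounded, because $\xi$ is holomorphic and tangent to $D_j$. Furthermore,
\begin{equation}\label{sum}
\textstyle\sum_jm_jr_j+\log|t|^2\quad\text{is smooth on }t^{-1}(\C).
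\end{equation}

For a large real number $L$, let
\[X_L:=t^{-1}(e^{-L/2}),\qquad Y_L:=\{y\in\cX:|t(y)|=e^{-L/2}\}.\]
By \eqref{sum}, on $Y_L$ we have $\sum_jm_jr_j=L+O(1)$, and so $r_j\le2L$. On $t^{-1}(\C^*)$ we define
\[\psi_L:=\tfrac43L^{-1/2}\sum_jr_j^{3/2},\qquad\Omega_L:=\Omega+\kappa'\,\ii\partial\bar\partial\psi_L,\]
\[H_L:=h\circ\varphi+\kappa h_0-\kappa'\operatorname{Im}\partial\psi_L(\xi),\]
where $\kappa'>0$ is chosen below. We have $\ii\partial\bar\partial\psi_L=d(\operatorname{Im}\partial\psi_L)$, and $\psi_L$ is $S^1$-invariant. Hence Cartan's formula gives $\Omega_L(\xi,\cdot)=dH_L$. Differentiating $\psi_L$, we find $\partial\psi_L=2\sum_j(r_j/L)^{1/2}\partial r_j$ and
\begin{equation}\label{form}
\Omega_L=\Theta_L+\kappa'\sum_j\frac{\ii\,\partial r_j\wedge\bar\partial r_j}{\sqrt{Lr_j}},\qquad
\Theta_L:=\Omega+2\kappa'\sum_j\sqrt{r_j/L}\;\ii\partial\bar\partial r_j.
\end{equation}
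Since $r_j/L\le2$ on $Y_L$, we can fix $\kappa'$ so small that, for all large $L$,
\begin{equation}\label{bounds}
\tfrac12\Omega\le\Theta_L\le2\Omega\quad\text{and}\quad|H_L-h\circ\varphi|\le\delta\qquad\text{at all points of }Y_L.
\end{equation}
In particular, $\Omega_L$ restricts to a K\"ahler form of class $[\omega]$ on $X_L\cong X$. Thus $(X_L,\Omega_L)$ is symplectomorphic to $(X,\omega)$.

At a point of $Y_L$, let $\nu$ be the component of $\xi$ that is $\Omega_L$-orthogonal to the complex hyperplane $\ker dt$. Then $\nu$ is an $S^1$-invariant vector field on $Y_L$, and the restriction of $H_L$ to $(X_L,\Omega_L)$ generates $\xi-\nu$. We describe $\nu$ in terms of the functions
\[b_j:=\frac{m_j\sqrt{r_j}}{\sum_lm_l^2\sqrt{r_l}},\qquad\text{which satisfy}\quad b_j\ge0,\quad\sum_jm_jb_j=1.\]

\begin{lemma}\label{normal}
As $L\to\infty$, we have $|\nu|\to0$ and $\partial r_j(\nu)+2\pi\ii\,b_j\to0$, uniformly on $Y_L$.
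\end{lemma}

\begin{proof}
By compactness, it suffices to argue along a sequence of points of $Y_L$, with $L\to\infty$, that converges to some $y\in t^{-1}(0)$ and along which each $r_j/L$ has a limit $\mu_j$. We have $\sum_jm_j\mu_j=1$, and $\mu_j=0$ if $y\notin D_j$. Let $S:=\sum_jm_j^2\sqrt{\mu_j}>0$. Then $b_j$ tends to $b_j^\infty:=m_j\sqrt{\mu_j}/S$.

By \eqref{form}, the vector $v:=\nu/(2\pi\ii)$ minimizes
\[Q(v):=L\,|v|^2_{\Omega_L}=L\,|v|^2_{\Theta_L}+\kappa'\sum_j\frac{|\partial r_j(v)|^2}{\sqrt{r_j/L}}\]
subject to $(dt/t)(v)=1$. Choose coordinates near $y$ that include equations $z_j$ of the divisors through $y$, with $t=\prod_jz_j^{m_j}$. The vector
\[v':=\sum_{\mu_j>0}b_j^\infty\,z_j\frac{\partial}{\partial z_j}\]
satisfies the constraint. If $\mu_j>0$, then $z_j$ is exponentially small in $L$; hence so is $|v'|$. For every $j$, we have $\partial r_j(v')=-b_j^\infty+O(|v'|)$. Since $r_j\ge1$, the first term of $Q(v')$ and the terms with $\mu_j=0$ tend to zero. Therefore
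\begin{equation}\label{min}
\limsup Q(v)\le\lim Q(v')=\kappa'\sum_{\mu_j>0}\frac{(b_j^\infty)^2}{\sqrt{\mu_j}}=\frac{\kappa'}{S}.
\end{equation}
By \eqref{bounds}, this gives $|v|^2=O(1/L)$, which is the first assertion.

It also shows that the numbers $-\partial r_j(v)$ are bounded. Let $(x_j)$ be any limit point of this tuple. By \eqref{min}, we have $x_j=0$ when $\mu_j=0$, and $\sum_{\mu_j>0}|x_j|^2/\sqrt{\mu_j}\le1/S$. By \eqref{sum} and $|v|\to0$, we have $\sum_jm_jx_j=1$. So equality holds in the Cauchy--Schwarz inequality
\[1=\Big|\sum_jm_jx_j\Big|^2\le S\sum_{\mu_j>0}\frac{|x_j|^2}{\sqrt{\mu_j}}.\]
Hence $(x_j)$ is proportional to $(m_j\sqrt{\mu_j})$, which forces $x_j=b_j^\infty$.
\end{proof}

\subsection{The periodic orbits}
We now turn fast periodic orbits into an arc in $X$. This is analogous to the relation between arcs and fixed points of the monodromy of a hypersurface singularity \cite{DL}.

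\begin{proposition}\label{slow}
If $L$ is large enough, then the flow of $H_L$ on $X_L$ has no periodic orbit of period $\tau\in(0,1-\delta]$ through a point at which $\operatorname{dist}(h\circ\varphi,\Z)\ge\delta$.
\end{proposition}

\begin{proof}
Suppose that there are such orbits $\gamma_n$ in $X_{L_n}$, with $L_n\to\infty$ and periods $\tau_n$, and let $\gamma_n(0)$ be the point in question. Passing to a subsequence, we may assume that
\[\tau_n\to\tau\in[0,1-\delta],\qquad\gamma_n(0)\to y\in t^{-1}(0),\qquad r_j(\gamma_n(0))/L_n\to\mu_j.\]
We have
\begin{equation}\label{nonint}
h(\varphi(y))\notin\Z.
\end{equation}
So $y$ is not a fixed point. This means that $\xi(y)\ne0$, and that the stabilizer of $y$ in $S^1$ is finite.

\emph{Step 1: the period is positive.} Suppose that $\tau=0$. Then the loops $\gamma_n$ shrink to $y$. By Lemma~\ref{normal}, their velocities $\xi-\nu$ converge uniformly to $\xi(y)\ne0$ in a chart. But the mean velocity of a loop in a chart is zero. Hence $\tau>0$.

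\emph{Step 2: the action of $\zeta:=e^{2\pi\ii\tau}$ at $y$.} Let $c_n(\theta):=e^{-2\pi\ii\theta}\cdot\gamma_n(\theta)$. As $\nu$ is invariant, $c_n$ is an integral curve of $-\nu$ in $Y_{L_n}$. By Lemma~\ref{normal}, we have $c_n\to y$ and $r_j(c_n)/L_n\to\mu_j$, uniformly on $[0,1]$. So each $b_j(c_n)$ converges uniformly to a constant $b_j^\infty\geq0$. We have $\sum_jm_jb_j^\infty=1$, and $b_j^\infty=0$ if $y\notin D_j$. From now on, $j$ ranges over the divisors through $y$.

The periodicity of $\gamma_n$ means that
\begin{equation}\label{return}
c_n(\tau_n)=e^{-2\pi\ii\tau_n}\cdot c_n(0).
\end{equation}
Taking limits, we see that $\zeta$ fixes $y$. Therefore $\tau=p/q$, for some coprime integers $0<p<q$.

Let $z_j$ be a local equation of $D_j$ at $y$. Since $(dz_j/z_j)(\nu)=-\partial r_j(\nu)+O(|\nu|)$, Lemma~\ref{normal} gives
\[\frac{z_j(c_n(\tau_n))}{z_j(c_n(0))}=\exp\Big(-\int_0^{\tau_n}\frac{dz_j}{z_j}(\nu)\,d\theta\Big)\longrightarrow e^{-2\pi\ii\tau b_j^\infty}.\]
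As $D_j$ is invariant, the quotient $z_j(u\cdot y')/z_j(y')$ extends to a nonvanishing holomorphic function of $(u,y')$ near $(\zeta^{-1},y)$. By \eqref{return}, its value at this point is the above limit. Equivalently, the function $(z_j\circ\zeta)/z_j$ takes the value $\chi_j:=e^{2\pi\ii\tau b_j^\infty}$ at $y$. Since $\zeta^q=1$, we have $\chi_j^q=1$. Thus the numbers $n_j:=p\,b_j^\infty$ are nonnegative integers, and
\begin{equation}\label{weights}
\chi_j=e^{2\pi\ii n_j/q},\qquad\sum_jm_jn_j=p.
\end{equation}

\emph{Step 3: the arc.} Replace $z_j$ with $\frac1q\sum_{l=0}^{q-1}\chi_j^{-l}\,z_j\circ\zeta^l$. This is again a local equation of $D_j$, and now $z_j\circ\zeta=\chi_jz_j$. As $\zeta$ has finite order, we can complete the $z_j$ to a coordinate system centered at $y$ that consists of eigenfunctions of $\zeta$.

For a small constant $\epsilon>0$ and $|\sigma|<1$, let $y_\epsilon(\sigma)$ be the point with $z_j=\epsilon\sigma^{n_j}$ and all other coordinates zero. By \eqref{weights}, the function $t(y_\epsilon(\sigma))$ vanishes to order exactly $p$ at $\sigma=0$, and
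\[y_\epsilon(e^{2\pi\ii/q}\sigma)=\zeta\cdot y_\epsilon(\sigma).\]
Since $\pi$ is invariant, $\pi(y_\epsilon(\sigma))$ is a holomorphic function of $s=\sigma^q$. Near $0$, we write it as $[a(s)]$, where $a(s)$ is an arc in $\widehat X$. For small $\sigma\neq0$, we then have
\[\varphi(y_\epsilon(\sigma))=\Big[\sum_kt(y_\epsilon(\sigma))^{-k}\,a_k(\sigma^q)\Big].\]

Let $c$ be the level of $a(0)$. The term with $k=c$ has order exactly $-pc$ in $\sigma$. A term with $k<c$ has order at least $-pk>-pc$. By Definition~\ref{transversal}(2), a term with $k>c$ has order at least
\[q(k-c)-pk=(q-p)(k-c)-pc>-pc.\]
Hence $\varphi(y_\epsilon(0))\in\PP(V_c)$, and $h(\varphi(y_\epsilon(0)))$ is an integer. But $y_\epsilon(0)\to y$ as $\epsilon\to0$, which contradicts \eqref{nonint}.
\end{proof}

\begin{theorem}\label{criterion}
Let $X\subset\PP(V)$ be a smooth connected projective variety, and let $V=V_0\oplus\ldots\oplus V_d$ be a transversal grading. If $\omega$ is a K\"ahler form on $X$ such that $[\omega]-[\fs]$ is a K\"ahler class or zero, then $\chz(X,\omega)\ge d$.
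\end{theorem}

\begin{proof}
The case $[\omega]=[\fs]$ follows from the other one, by applying it to $a\omega$ and letting $a$ decrease to $1$. So we may work in the setting of Section~\ref{degeneration}.

By Definition~\ref{transversal}(1), there are points $x_0,x_1\in X$ of levels $0$ and $d$. We have $h(t\cdot x_0)=0$, and $h(t\cdot x_1)\to d$ as $t\to0$. By \eqref{bounds}, for large $L$ the function $H_L$ takes on $X_L$ a value at most $\delta$ and a value at least $d-2\delta$. Fix such an $L$ for which Proposition~\ref{slow} also holds.

Choose a smooth function $f:\R\to\R$ with $0\le f'\le1-\delta$, as follows. We require $f'=0$ outside $[0,d]$ and within distance $3\delta$ of $\Z$. We require $f'=1-\delta$ at the points of $[0,d]$ at distance at least $4\delta$ from $\Z$. Then $f\circ H_L$ attains its minimum and its maximum on nonempty open subsets of $X_L$, and its oscillation is at least $(1-\delta)(1-8\delta)d$.

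A nonconstant orbit of $f\circ H_L$ lies in a level set of $H_L$ on which $f'(H_L)>0$. By \eqref{bounds}, we have $\operatorname{dist}(h\circ\varphi,\Z)\ge\delta$ there. If this orbit had period at most $1$, it would be a reparametrized orbit of $H_L$ of period at most $1-\delta$, contrary to Proposition~\ref{slow}. Thus $f\circ H_L$ is admissible on $(X_L,\Omega_L)\cong(X,\omega)$. It remains to let $\delta\to0$.
\end{proof}

The criterion also applies to varieties with no symmetry.

\begin{corollary}
If a smooth connected projective variety $X\subset\PP(V)$ is not a linear subspace, then $\chz(X,\fs)\ge2$.
\end{corollary}

\begin{proof}
Pick $a\in\widehat X$. Let $V_0:=\C a$, let $V_0\oplus V_1$ be the tangent space to $\widehat X$ at $a$, and let $V_2$ be a complement. As $X$ is not linear, $\widehat X$ is not contained in $V_0\oplus V_1$. The only nontrivial case of Definition~\ref{transversal}(2) is $c=0$, $k=2$, and it holds by the choice of $V_1$.
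\end{proof}

\subsection{The formula for the capacity}

\begin{theorem}\label{main}
For every semisimple $G$ and every real dominant weight $\lambda\neq0$, we have
\[\chz(\cO_\lambda,\omega_\lambda)=d(\lambda)=\langle\lambda,\beta_1^\vee+\ldots+\beta_r^\vee\rangle.\]
This number is the smallest $\lambda$-weight of a path from $w_0$ to $1$ in $\QBG(W)$.
\end{theorem}

\begin{proof}
The upper bound is Proposition~\ref{upper}. For the lower bound, write $\lambda=\sum_ia_i\varpi_i$. Choose $\lambda'=\sum_ia_i'\varpi_i$ with rational coefficients, such that $0<a_i'<a_i$ if $a_i>0$, and $a_i'=0$ otherwise. Let $m$ be a positive integer such that $m\lambda'$ is integral, and embed $G/P$ in $\PP(V(m\lambda'))$. The class $[m\omega_\lambda]-[\fs]$ corresponds to $m(\lambda-\lambda')$, so it is K\"ahler by Section~\ref{orbits}. Proposition~\ref{pbw} and Theorem~\ref{criterion} give
\[m\,\chz(\cO_\lambda,\omega_\lambda)=\chz(\cO_\lambda,m\omega_\lambda)\ge d(m\lambda')=m\,d(\lambda').\]
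Now divide by $m$, and let $\lambda'\to\lambda$.

By Proposition~\ref{level}, any path from $w_0$ to $1$ has $\lambda$-weight at least $d(\lambda)$ when $\lambda$ is a fundamental weight. By linearity, the same holds for all dominant $\lambda$. The greedy path attains this value, by Lemma~\ref{cascade}(3).
\end{proof}

\begin{example}
Algorithm~\ref{greedy} gives the following values. We write $\lambda=\sum_i\lambda_i\varepsilon_i$ in the classical types, and $\lambda=\sum_ia_i\varpi_i$, with Bourbaki's numbering, in the exceptional ones. For a product of orbits, the values add.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l}
\text{type}&\chz(\cO_\lambda,\omega_\lambda)\\ \hline
A_{n-1}&\sum_{i\le n/2}(\lambda_i-\lambda_{n+1-i})\\
B_n&2\sum_{i\le n,\ i\text{ odd}}\lambda_i\\
C_n&\lambda_1+\ldots+\lambda_n\\
D_n&2\sum_{i<n,\ i\text{ odd}}\lambda_i\\
E_6&2a_1+2a_2+4a_3+6a_4+4a_5+2a_6\\
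E_7&2a_1+5a_2+6a_3+8a_4+7a_5+4a_6+3a_7\\
E_8&4a_1+8a_2+10a_3+14a_4+12a_5+8a_6+6a_7+2a_8\\
F_4&2a_1+6a_2+4a_3+2a_4\\
G_2&2a_1+2a_2
\end{array}
\]
\end{example}

\end{document}
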